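\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dlog}{\operatorname{dlog}}
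\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tL}{\widetilde{\Lambda}}

\title{Reachability in the Grassmannian cluster category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jensen, King and Su categorified the Grassmannian cluster algebra by a category $\CM(A)$ of Cohen-Macaulay modules. We prove that every cluster tilting object in $\CM(A)$ is reachable by mutation, so that the cluster variables correspond to all the indecomposable rigid modules. We deduce the reachability conjecture of Geiss, Leclerc and Schr\"oer for the preprojective algebras of Dynkin type $A$. The proof attaches to an indecomposable rigid module a rigid closed gallery of flags, and compares the birational torus charts defined by such galleries.

\medskip
\noindent\emph{2020 Math. Subj. Class.} 13F60 (primary), 14M15, 16G20, 16G50 (secondary).
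\end{abstract}

\maketitle

\section{Introduction}

Scott \cite{Sc} proved that the homogeneous coordinate ring $\CC[\Gr_{m,n}]$ is a cluster algebra. Apart from a short list of cases, it has infinitely many cluster variables, and these are defined only recursively. One purpose of additive categorification is to describe them without recursion.

Geiss, Leclerc and Schr\"oer \cite{GLS06,GLS08} did this for unipotent groups and cells, using modules for preprojective algebras. Building on their work, Jensen, King and Su \cite{JKS16} introduced a Frobenius category $\CM(A)$ with a cluster character $M\mapsto\Psi_M$ taking values in $\CC[\Gr_{m,n}]$. In \cite{JKS22} they showed that every cluster tilting object $T$ in $\CM(A)$ also determines the data $(\mathsf{B}(T),\mathsf{L}(T))$ of a quantum seed.

In both theories the recursion survives in one hypothesis. Clusters correspond to the cluster tilting objects that are \emph{reachable}, that is, obtained from an initial one by mutations. Cluster variables correspond to their indecomposable summands, which are also called reachable. Geiss, Leclerc and Schr\"oer conjectured that the hypothesis always holds (see \cite[\S1.4]{GLS12}). The analogous statement is true for cluster categories of acyclic \cite{BMRRT} and tubular \cite{BKL} type. It is false for $2$-Calabi-Yau categories in general \cite{Pl}. Our main result settles the question for all Grassmannians.

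\begin{theorem}[Theorem~\ref{thm:main}]
Every cluster tilting object in $\CM(A)$ is reachable. Hence $M\mapsto\Psi_M$ is a bijection from the isomorphism classes of rigid modules in $\CM(A)$ to the cluster monomials of $\CC[\Gr_{m,n}]$.
\end{theorem}

In particular, by \cite{JKS22}, the pairs $(\mathsf{B}(T),\mathsf{L}(T))$ form a single mutation class, which is that of the quantum Grassmannian. The original conjecture follows in type $A$.

\begin{theorem}[Theorem~\ref{thm:preproj}]
Any two basic maximal rigid modules for a preprojective algebra of Dynkin type $A$ are related by a sequence of mutations.
\end{theorem}

Thus, in type $A$, an element of Lusztig's dual semicanonical basis is a cluster monomial exactly when the corresponding component of the nilpotent variety has a dense orbit. Our method does not treat the other Dynkin types.

The proof does not construct a mutation sequence directly. We first allow \emph{birational} torus charts and mutations at arbitrary primitive monomials. We show that a monomial in a chart obtained in this way is a Laurent monomial in an actual cluster, provided that its Hamiltonian flow stays inside the cluster variety (Theorem~\ref{thm:flow}). This uses the geometric view of mutation due to Gross, Hacking and Keel \cite{GHK} and a connectedness theorem of Cao and Li \cite{CL}. Related results for surfaces are in \cite{HK}.

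Birational charts come from closed galleries of flags. The main step is to prove that extending a gallery by a \emph{rigid} gallery changes its chart only by birational mutations (Theorem~\ref{thm:ext}). Closed galleries and their extension groups are an elementary form of the sheaf categories of Shende, Treumann and Zaslow \cite{STZ}. Our moves are those of the weave calculus \cite{CGGS}, the coordinates come from Deodhar \cite{De}, and the $2$-form is a version of Mellit's \cite{Me}.

Finally, an indecomposable rigid module $M$ is a closed polygon in an affine building. A suitable Gauss map of this polygon, in the sense of Kapovich, Leeb and Millson \cite{KLM}, gives a rigid gallery. The associated determinant, which is a semi-invariant of the kind introduced by Schofield \cite{Sch}, turns out to be $\Psi_M$.

The paper is organised as follows. Section~\ref{sec:gcc} collects the known results that we use. Section~\ref{sec:charts} treats birational charts. Section~\ref{sec:gal} constructs the chart of a gallery and Section~\ref{sec:ext} studies extensions. In Section~\ref{sec:mod} we pass from modules to galleries, and in Section~\ref{sec:reach} we prove the theorems above.

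\section{The Grassmannian cluster category}\label{sec:gcc}

Two cluster variables are \emph{compatible} if some cluster contains both. We use the following facts about skew-symmetric cluster algebras, with the terminology of \cite{FZ}.

\begin{itemize}
\item[(C1)] Pairwise compatible variables lie in a common cluster. The seeds containing a given set of variables are connected by mutations that fix these variables \cite{CL}.
\item[(C2)] Let $x$ be a cluster variable, expanded in a cluster $(x_j)$. If $x_k$ does not occur in the denominator, then $x$ and $x_k$ are compatible \cite{CL}. The same holds if $y_k$ does not occur in the $F$-polynomial \cite{FG}.
\item[(C3)] The Newton polytope of an $F$-polynomial is the convex hull of the dimension vectors of the submodules of a nilpotent quiver representation \cite{DWZ,Fei}. Taking a composition series, we see that a linear function vanishing on this polytope vanishes on the $k$th basis vector whenever $y_k$ occurs.
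\end{itemize}

Fix $1<m<n-1$. The algebra $A$ of \cite{JKS16} is the completed path algebra of the quiver with vertex set $\ZZ/n$ and arrows $x\colon a-1\to a$ and $y\colon a\to a-1$, modulo $xy=yx$ and $x^m=y^{n-m}$. Put $t=xy$. The objects of $\CM(A)$ are the $A$-modules that are free of finite rank over $\CC[[t]]$. If we regard each $x$ as an inclusion, then a module $M$ of rank $r$ is a chain of lattices
\begin{equation}\label{eq:chain}
M_0\subseteq M_1\subseteq\dots\subseteq M_n=t^{m-n}M_0,\qquad tM_a\subseteq M_{a-1},
\end{equation}
in $\CC((t))^r$. It is \emph{rigid} if $\Ext^1_A(M,M)=0$. The modules of rank one are reachable, and their characters are the Pl\"ucker coordinates $\Delta_I$.

We regard $\CC[\Gr_{m,n}]$ as the ring of $\mathrm{SL}_m$-invariants of vectors $v_1,\dots,v_n\in\CC^m$. For $1\leq a<n$, substitute $v_{a+1}+cv_a$ for $v_{a+1}$ in a non-zero function $f$. Let $\eps_a(f)$ be the degree of the result in $c$, and let $E_af$ be its leading coefficient. For a module $M$, let $E_aM$ be the submodule in which $M_a$ is replaced by $M_{a-1}+tM_{a+1}$, and let $\eps_a(M)$ be its codimension.

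Homogenising Lusztig's dual semicanonical basis \cite{Lu}, as in \cite{GLS08,JKS16}, gives a basis of $\CC[\Gr_{m,n}]$ whose elements are homogeneous in each $v_a$. They are the characters $\Psi_N$ of \emph{generic} modules $N$, one for each irreducible component of the relevant module varieties. The following properties are standard \cite{Lu,GLS08,GLS11}.

\begin{itemize}
\item[(B1)] A rigid module is generic, and it is the only generic module in its component. If $N$ is generic, $M$ is rigid and $\Ext^1_A(M,N)=0$, then $\Psi_M\Psi_N=\Psi_{M\oplus N}$ is the basis element with generic module $M\oplus N$.
\item[(B2)] If $N$ is generic, then so is $E_aN$, and we have $\eps_a(\Psi_N)=\eps_a(N)$ and $E_a\Psi_N=\Psi_{E_aN}$. A basis element $f$ is determined by $\eps_a(f)$ and $E_af$.
\end{itemize}

\emph{From here until the end of Section~\ref{sec:ext}, we assume that $m$ and $n$ are coprime.} Let $X$ be the subvariety of the cone over $\Gr_{m,n}$ on which the $n$ frozen Pl\"ucker coordinates are equal to $1$. By coprimality, rescaling the $v_a$ identifies the locus where these coordinates are non-zero with $X\times(\CC^\times)^n$. So $X$ is smooth and irreducible, of dimension $\rho=(m-1)(n-m-1)$, and a point of $X$ is determined by the lines $\CC v_a$. The ring $\CC[X]$ is the coefficient-free cluster algebra, and it equals the upper cluster algebra \cite{Sc,MS}.

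As initial cluster $(x_1,\dots,x_\rho)$ we take the non-frozen $\Delta_I$ for which $I$ is the union of an initial interval and one other interval. Its quiver is a parallelogram in the triangular lattice. Its exchange matrix is $B=(b_{ij})=\pm(S-S^{\mathsf t})$, where $S$ is the tensor product of the Euler matrices of types $A_{m-1}$ and $A_{n-m-1}$. Hence
\[
\det B=\prod(1-\zeta\zeta')=1,
\]
where $\zeta$ and $\zeta'$ run over the non-trivial $m$th and $(n-m)$th roots of unity. In any seed, put $\hat y_k=\prod_j x_j^{b_{jk}}$. By \cite{BFZ}, a Laurent polynomial lies in $\CC[X]$ if and only if
\begin{equation}\label{eq:upper}
\text{its coefficient of $x_k^{-d}$ is divisible by $(1+\hat y_k)^d$, for all $k$ and all $d>0$.}
\end{equation}

\begin{itemize}
\item[(B3)] The $\Psi_N$, for $N$ generic without projective summands, restrict to a basis of $\CC[X]$. In the cluster of a reachable object $T$, we have
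\[
\Psi_N=x^{g}\sum_e\chi\bigl(\Gr_e\Ext^1_A(T,N)\bigr)\,\hat y^e.
\]
The lowest terms ($e=0$) of these basis elements are distinct, and so are the highest terms.
\end{itemize}
For this see \cite[\S\S1.4--1.6]{GLS12} and \cite{Pl}. The claim about highest terms follows from the one about lowest terms, because the syzygy functor permutes the basis.

\section{Birational charts}\label{sec:charts}

Let $\FF=\CC(X)$ and let
\[
\Omega=\sum_{i<j}b_{ji}\dlog x_i\wedge\dlog x_j.
\]
This form is regular on $X$, and it has the analogous expression in every cluster. For a multiplicative group $\Gamma$ of functions, we write $\bigwedge^2\Gamma$ for the complex span of the forms $\dlog a\wedge\dlog b$ with $a,b\in\Gamma$.

\begin{definition}
A \emph{chart} is a subgroup $\Lambda\subseteq\FF^\times$, generated by $\CC^\times$ and $\rho$ algebraically independent elements, such that $\Omega\in\bigwedge^2\Lambda$. Two charts $\Lambda,\Lambda'$ are \emph{adjacent} if they generate the same subfield of $\FF$ and $\Lambda/(\Lambda\cap\Lambda')$ has rank at most one. We write $\sim$ for the equivalence relation generated by adjacency. A chart is \emph{tame} if it is equivalent to the chart $\Lambda_0$ generated by the initial cluster.
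\end{definition}

Suppose that $\Lambda$ generates $\FF$ and that $\Omega$ is integral and unimodular in $\Lambda$, as is the case for $\Lambda_0$. Each $y\in\Lambda$ then determines a cocharacter $\theta_y\colon\Lambda/\CC^\times\to\ZZ$, by requiring that the contraction of $\Omega$ with $\theta_y$ be $\dlog y$. We have $\theta_y(y')=-\theta_{y'}(y)$.

Call $y$ \emph{primitive} if its class in $\Lambda/\CC^\times$ is primitive. The \emph{mutation} of $\Lambda$ at such a $y$ is the image of the map
\begin{equation}\label{eq:mut}
a\longmapsto a\,w^{-\theta_y(a)},\qquad w=1+y^{\pm1}.
\end{equation}
Both signs give the same image, and both maps preserve $\Omega$. Note that the scalar factor in $y$ matters here.

\begin{lemma}\label{lem:tame}
Every tame chart is obtained from $\Lambda_0$ by a sequence of mutations.
\end{lemma}

\begin{proof}
Let $\Lambda$ be as above and let $\Lambda'\neq\Lambda$ be adjacent to it. Both groups are saturated in $\FF^\times$. So they are generated by $\Gamma=\Lambda\cap\Lambda'$ together with single elements $x$ and $x'$, and $x'$ is a fractional linear function of $x$ over $\CC(\Gamma)$. The form $\Omega^{\rho/2}$ is an invariant volume form on both tori. Hence, after inverting $x'$ if necessary, $x'=fx$ with $f\in\CC(\Gamma)$.

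By unimodularity, $\Omega\equiv\dlog x\wedge\dlog y$ modulo $\bigwedge^2\Gamma$ for a primitive $y\in\Gamma$. Then $\theta_y$ vanishes on $\Gamma$ and $\theta_y(x)=1$. Comparing with the expression for $\Omega$ in $\Lambda'$ gives $\dlog f\wedge\dlog y\in\bigwedge^2\Gamma$. Thus $f$ is a monomial on each level set of $y$. It is therefore an element of $\Gamma$ times a product of factors $(1+cy)^{\pm1}$ with $c\in\CC^\times$. Each such factor is produced by a mutation at $(cy)^{\mp1}$.
\end{proof}

The torus of a tame chart need not be an open subset of $X$. Nevertheless, we have the following.

\begin{theorem}\label{thm:flow}
Let $h$ be an element of a tame chart. Suppose that $\CC^\times$ acts on a non-empty open subset $X^\circ\subseteq X$, and that the contraction of $\Omega$ with the generating vector field is a non-zero constant multiple of $\dlog h$. Then $h$ is a scalar multiple of a Laurent monomial in some cluster of $\CC[X]$.
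\end{theorem}

\begin{proof}
Choose a sequence of mutations from $\Lambda_0$ to a chart $\Lambda_1$ containing $h$. We will realise it in a larger cluster algebra.

\emph{Step 1: valuations.} Let $y$ be primitive in a tame chart. Choose coordinates $(x,y,z_3,\dots,z_\rho)$ in the chart with $\theta_y(x)=1$ and $\theta_y(z_i)=0$. For $\nu\in\ZZ$, let $D_\nu(y)$ be the valuation of $\FF$ that is monomial in $(x,1+y,z_3,\dots,z_\rho)$, with values $(\nu,1,0,\dots,0)$. Thus $D_0(y)$ is the divisor $1+y=0$ of the torus and $D_{-\nu}(y)=D_\nu(y^{-1})$.

Mutation at $y$ turns $D_\nu(y)$ into the valuation $D_{\nu-1}(y)$ of the new chart. It leaves the other divisors of the torus unchanged. For a primitive $y_*\neq y^{\pm1}$, put $b=\theta_y(y_*)$ and
\begin{equation}\label{eq:ymut}
y_*'=y_*\,y^{[b]_+}(1+y)^{-b},
\end{equation}
where $[b]_+=\max(b,0)$. Then $D_\nu(y_*')=D_\nu(y_*)$ for $\nu\geq1$. To see this, use coordinates $(x,y_*,z_i)$ chosen for $y_*$. If $b\neq0$, choose the sign in \eqref{eq:mut} so that $w\equiv1$ modulo $x$. If $b=0$, then $y_*'=y_*$ and $w$ is a unit at the generic point of $\{x=0,\ y_*=-1\}$. In both cases \eqref{eq:mut} sends $y_*$ to $y_*'$, and it is a change of local coordinates at that point which preserves the valuations.

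\emph{Step 2: a larger seed.} Consider a finite family $(y_j)_{j\in J}$ of primitive elements, with repetitions allowed. Put $\theta_j=\theta_{y_j}$ and $b_{ij}=\theta_i(y_j)$. To mutate at $k\in J$, we mutate the chart at $y_k$, invert $y_k$, and apply \eqref{eq:ymut} to the other members. This is the mutation of $Y$-seeds of \cite{FZ}.

Start in $\Lambda_0$ with $y_i=\hat y_i$ for $1\leq i\leq\rho$. For each mutation in our sequence, add one \emph{extra} index, obtained by mutating the required element back to $\Lambda_0$. Then each mutation in the sequence takes place at a member of the current family.

If $y$ occurs $d(y)$ times in the family, give the corresponding indices the \emph{depths} $1,\dots,d(y)$. Initially, the indices $1,\dots,\rho$ have depth $1$. We always perform the mutation at $y$ at the index of depth $1$. This index acquires depth $1$ among those carrying $y^{-1}$, and the other indices keep their relative order.

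Let $\cD$ consist of the prime divisors of the torus and the $D_\nu(y)$ with $1\leq\nu\leq d(y)$. By Step 1, this set does not change under mutation. It contains the prime divisors of $X$, since $\{x_i=0\}$ is $D_1(\hat y_i)$. We call its other elements \emph{extra}, and we take divisors of functions with respect to $\cD$. For an index $j$ of depth $d_j$, put
\[
Z_j=\sum_{\nu=d_j}^{d(y_j)}D_\nu(y_j).
\]
Mutation at $k$ changes only $Z_k$, say to $Z_k'$. Evaluating each valuation, we find
\begin{equation}\label{eq:div}
\dv a=\sum_j\theta_j(a)Z_j,\qquad \dv(1+y_k)=Z_k+Z_k'-\sum_j[-b_{jk}]_+Z_j,
\end{equation}
for $a$ in the current chart.

Let $\mathcal A^+$ be the cluster algebra with principal coefficients whose exchange matrix is the initial $(b_{ij})_{i,j\in J}$. Send its initial variables to indeterminates $\tau_j$ over $\FF$, and its coefficients to $y_j\prod_i\tau_i^{-b_{ij}}$. Define $\dv\tau_j$ to be the initial $Z_j$. By \eqref{eq:div}, the coefficients have divisor zero. The exchange relations and \eqref{eq:div} then show that the $j$th variable of each seed along our sequence has divisor the current $Z_j$.

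\emph{Step 3: the flow.} Now let $y_j,\theta_j,Z_j$ and the variables $x_j^+$ refer to the final seed. Let $\mathbb T$ be the torus of $\Lambda_1$ and put $\theta=\theta_h$. The vector field of $\theta$ is proportional to that of the given action. So the birational map $\mathbb T\dashrightarrow X^\circ$ is equivariant, after passing to finite covers of $\CC^\times$.

This map is not regular at the generic point of an extra divisor in $\mathbb T$. Otherwise it would be \'etale there, because it preserves $\Omega^{\rho/2}$, and the divisor would be a divisor of $X$. Hence the extra divisors in $\mathbb T$ are $\theta$-invariant.

Let $j$ be an extra index, and let $F$ be the $F$-polynomial of $\tau_j$ with respect to the final seed. The divisor of $\tau_j$ is a sum of extra divisors. By the separation formula, its restriction to $\mathbb T$ is the divisor of the Laurent polynomial $F(y)$. Therefore $F(y)$ is $\theta$-homogeneous.

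We claim that $d\mapsto\theta(y^d)$ vanishes on the Newton polytope of $F$. Since the $y_j$ are dependent, we must rule out cancellation. Let $\operatorname{val}$ be the monomial valuation defined by $\theta$ or by $-\theta$. It remains monomial after any mutation, so
\[
\operatorname{val}(1+y')=\min(0,\operatorname{val}y')
\]
for every member $y'$ of every mutated family. The recursion for $F$-polynomials now shows that $\operatorname{val}F(y)$ is the tropical value of $F$, which is the minimum of $\operatorname{val}(y^d)$ over the Newton polytope. Using both signs, homogeneity, and the constant term $1$ of $F$, we obtain the claim.

We have $\theta(y_k)=-\theta_k(h)$. By (C3) and (C2), every $x_k^+$ with $\theta_k(h)\neq0$ is compatible with every extra $\tau_j$. By (C1), these $x_k^+$ lie in a cluster obtained from the initial one by mutating only at $1,\dots,\rho$. They therefore correspond to variables $x_k'$ of a single cluster of $\CC[X]$. The divisor of $x_k'$ on $X$ is the restriction of $Z_k$, again by the separation formula. By \eqref{eq:div}, the function $h/\prod_k(x_k')^{\theta_k(h)}$ is a unit on $X$. It is thus a scalar multiple of a Laurent monomial in the same cluster.
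\end{proof}

\section{Galleries and their charts}\label{sec:gal}

A \emph{gallery} in a vector space $U$ is a closed sequence of complete flags
\[
F_0,F_1,\dots,F_\ell=F_0
\]
in which consecutive flags differ in exactly one subspace. Its \emph{word} has the letter $\sigma_j$ wherever the subspace of dimension $j$ changes. We draw the word as a wiring diagram, from left to right, and we work up to commutation of distant letters. Each cell of the diagram carries a subspace, and the subspaces increase upwards. The \emph{base flag} $F_0$ sits at both ends, which are identified.

Let $\mathfrak b_s\subseteq\gl(U)$ be the stabiliser of $F_s$ and let $\mathfrak n_s$ be its nilradical. The $s$th crossing lies between $F_{s-1}$ and $F_s$. An infinitesimal deformation of the gallery is given by elements $A_s\in\gl(U)$, each moving the two flags at the $s$th crossing, such that $A_{s+1}-A_s\in\mathfrak b_s$.

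A \emph{decoration} is a choice of volume element for the subspace in each cell. At a crossing, the product of the determinant lines of the left and right cells is canonically isomorphic to the product for the upper and lower cells. Comparing the volume elements gives a non-zero scalar, the \emph{weight} of the crossing.

A triangle or bigon in the diagram is \emph{empty} if it is a cell. We use three \emph{moves}, always away from the base flag.
\begin{itemize}
\item A \emph{triangle move} exchanges $\sigma_j\sigma_{j+1}\sigma_j$ and $\sigma_{j+1}\sigma_j\sigma_{j+1}$, keeping the outer flags. We decorate the new cell so that one new weight is $1$. The other two are then monomials in the old weights, up to sign.
\item If the cells to the left and right of an empty bigon $\sigma_j\sigma_j$ carry the same subspace, we \emph{cancel} the two letters, keeping one of the two volume elements.
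\item If they carry different subspaces, we \emph{pinch} the bigon to a single letter $\sigma_j$. This produces one new weight.
\end{itemize}

Let $Y$ be a decorated gallery over an extension field of $\CC$, and let $\Gamma\supseteq\CC^\times$ be a multiplicative group containing its weights. At each crossing choose a basis $g_s$ that is adapted to both flags and gives their volume elements up to factors in $\Gamma$. Put
\begin{equation}\label{eq:area}
\omega(Y)=\sum_s\tr\bigl(dg_s\,g_s^{-1}\wedge dg_{s+1}\,g_{s+1}^{-1}\bigr).
\end{equation}

\begin{lemma}\label{lem:form}
Modulo $\bigwedge^2\Gamma$, the form $\omega(Y)$ is independent of the choices. It is also unchanged by moves, provided that $\Gamma$ contains the new weights.
\end{lemma}

\begin{proof}
The sum \eqref{eq:area} makes sense for any cyclic sequence of bases, and it is additive when this polygon is cut along a diagonal. It is unchanged if all the $g_s$ are multiplied on the left by one matrix, or if one $g_s$ is multiplied on the right by a complex matrix. It follows that
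\begin{itemize}
\item[$(*)$] the sum lies in $\bigwedge^2\Gamma$ if $g_s=g\,b_sc_s$ for all $s$, where $b_s$ is upper triangular with diagonal entries in $\Gamma$ and $c_s$ is complex.
\end{itemize}
Changing one $g_s$ changes \eqref{eq:area} by two triangles. Each consists of bases adapted to a single flag, so $(*)$ applies. For a commutation, a triangle move or a cancellation, one basis serves for all the crossings involved. A pinch involves three distinct lines in a two-dimensional subquotient. After rescaling by $\Gamma$, their chosen vectors are $e$, $e'$ and $e+e'$. So the three bases can be chosen to differ by complex matrices.
\end{proof}

Let $P$ be the gallery in $\FF^m$, with word $(\sigma_1\cdots\sigma_{m-1})^n$, whose subspaces are spanned by cyclically consecutive vectors $v_a,\dots,v_{a+j}$ of the generic point of $X$. Its base flag is given by $v_1,\dots,v_m$. We decorate it by the $v_a\wedge\dots\wedge v_{a+j}$, so that all its weights are $\pm1$. Put $\omega=\omega(P)$.

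Tangent vectors to $X$ are the deformations of $P$ that fix the weights, modulo $\gl_m$. They are thus given by sequences $(A_s)$ with $A_{s+1}-A_s\in\mathfrak n_s$. Summation by parts gives
\begin{equation}\label{eq:omega}
\omega(A,A')=2\sum_s\tr\bigl(A_s(A'_{s+1}-A'_s)\bigr).
\end{equation}
This depends on $A_s$ only modulo $\mathfrak b_s$. So here $A$ may be any sequence that induces the correct deformation of the flags.

\begin{definition}\label{def:model}
Let $\widetilde\FF=\FF(u_1,u_2,\dots)$. A \emph{model} is a decorated gallery $Y$ together with a group $\Gamma$ that contains $\CC^\times$ and the weights, with $\Gamma/\CC^\times$ finitely generated. The flags are defined over $\FF$. The volume elements and the elements of $\Gamma$ are defined over $\FF$ up to monomials in the $u_i$. We require the following.
\begin{itemize}
\item[(M1)] Let $\chi\colon\Gamma/\CC^\times\to\widetilde\FF$ be a homomorphism to the additive group. Any infinitesimal deformation of the decorated gallery that varies each weight $c$ by $\chi(c)c$ is induced, modulo $\gl$, by a $\CC$-derivation $\partial$ of $\widetilde\FF$ with $\partial\log=\chi$ on $\Gamma$.
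\item[(M2)] $\omega(Y)\equiv\omega$ modulo $\bigwedge^2\Gamma$.
\end{itemize}
Choose a basis adapted to the decorated base flag. The volume element of each cell has a \emph{leading coordinate}, namely the Pl\"ucker coordinate indexed by its Schubert cell. This does not depend on the basis. Let $\tL(Y)$ be the group generated by $\Gamma$ and all the leading coordinates, and put $\Lambda(Y)=\tL(Y)\cap\FF^\times$.
\end{definition}

The gallery $P$, with $\Gamma=\CC^\times$, is a model. Its non-constant leading coordinates are the initial cluster variables, up to sign, so $\Lambda(P)=\Lambda_0$.

When we pinch a model, we adjoin the new weight to $\Gamma$. With this convention, moves take models to models. Indeed, (M2) is preserved by Lemma~\ref{lem:form}. For (M1), a deformation of the new gallery extends to one of the old gallery, with the old weights varying as prescribed. In the case of a pinch, the two old weights determine the middle cell and its volume element.

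\begin{proposition}\label{prop:chart}
The form $\omega$ is a non-zero constant multiple of $\Omega$. For every model $Y$, the group $\Lambda(Y)$ is a chart. A move replaces it by an adjacent chart.
\end{proposition}

\begin{proof}
Write $\tL=\tL(Y)$. Consider a crossing whose left and right subspaces lie in different Schubert cells. Its weight is then a monomial in the four leading coordinates, up to sign. Given the left flag, the right flag is either determined or varies in an affine line. Moreover, one basis is adapted to both flags and to $F_0$.

Now consider a crossing whose left and right subspaces lie in the same Schubert cell. Modulo the lower subspace, they are spanned by echelon vectors $e$ and $e+\tau e'$. Here $\tau$ is the weight times a monomial in the leading coordinates, and it determines the right flag. In both cases we can choose $g_s$ as in $(*)$, with $\tL$ in place of $\Gamma$. Hence $\omega\in\bigwedge^2\tL$.

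Let $S$ be the variety of pairs consisting of a homomorphism $\Gamma\to\CC^\times$ fixing $\CC^\times$ and a decorated complex gallery with the corresponding weights, the standard decorated base flag, and the same word and Schubert cells as $Y$. By the above, $S$ is the product of an affine space and a subvariety of a torus defined by binomial equations (cf.\ \cite{De}). The coordinates on the torus are the leading coordinates and the generators of $\Gamma$.

Translate $Y$ by a generic unitriangular matrix. By (M1), every tangent vector to $S$ at the resulting point is induced by a derivation. So this point is the generic point of a component $S'$ of $S$. Consequently a basis of $\tL/\CC^\times$ is algebraically independent, and $\CC(\tL)$ is algebraically closed in $\CC(S')$. Since the contraction of $\omega$ with each $u_i\,\partial/\partial u_i$ is zero, we obtain $\omega\in\bigwedge^2\Lambda(Y)$.

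In particular, $\omega\in\bigwedge^2\Lambda_0$. It is regular on $X$, because for $P$ the bases $g_s$ can be chosen among the $v_a$. The absence of a residue along $x_k=0$ means that the $k$th rows of the matrices of $\omega$ and $\Omega$ are proportional. The quiver is connected, so $\omega$ is a constant multiple of $\Omega$. If $A$ lies in the kernel of \eqref{eq:omega}, then there is a single matrix congruent to $A_s$ modulo $\mathfrak b_s$ for all $s$, and so $A$ is the zero tangent vector. Thus $\omega\neq0$. As $\Omega$ is non-degenerate, $\Lambda(Y)$ has rank $\rho$ and is a chart.

Let $Y'$ be obtained from $Y$ by a move. Only one leading coordinate is lost, so it remains to compare the fields. The group $\Lambda(Y')$ lies in $\CC(S')$ and is algebraic over $\CC(\Lambda(Y))$. It therefore lies in $\CC(\tL)\cap\FF=\CC(\Lambda(Y))$. After a triangle move or a pinch, $Y$ can be recovered from $Y'$ and $\Gamma$, so the opposite inclusion of fields holds too. After a cancellation, the lost coordinate either belongs to $\tL(Y')$ or is a free coordinate on $S$. So $\Lambda(Y)/\Lambda(Y')$ is torsion free of rank zero, and the two charts are equal.
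\end{proof}

\section{Extensions by rigid galleries}\label{sec:ext}

\begin{definition}
A decorated gallery $W$ in a complex vector space $V$ is \emph{rigid} if every infinitesimal deformation of its flags is induced by $\gl(V)$, and so is every infinitesimal deformation of the decorated gallery that fixes the weights.
\end{definition}

Moves preserve rigidity, for the same reason that they preserve (M1).

Let $Y$ and $W$ be galleries in $U$ and $V$, with scalars extended to $\FF$. A \emph{position} of $W$ relative to $Y$ is a wiring diagram with strands of two colours, whose monochromatic subdiagrams are those of $Y$ and $W$. Each cell $c$ carries subspaces $Y_c$ and $W_c$. Define
\[
H_s(W,Y)=\{\Phi\colon V\to U \mid \Phi(W_c)\subseteq Y_c\text{ for all cells $c$ of the $s$th flag}\}.
\]
A \emph{cocycle} consists of maps $\Phi_s\colon V\to U$, one for each crossing, whose \emph{jumps} $\Phi_{s+1}-\Phi_s$ lie in $H_s$. Let $\Ext(W,Y)$ be the space of cocycles, modulo the constant ones and those with $\Phi_s\in H_{s-1}\cap H_s$ for all $s$. A class $b$ defines a gallery $Y*_bW$ in $U\oplus V$, whose subspaces at the $s$th crossing are $(1+\Phi_s)(Y_c\oplus W_c)$.

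There are two kinds of empty bigon with one side of each colour. We call such a bigon a \emph{tip} if its lower side belongs to $Y$, and a \emph{bump} if its upper side does. We record some elementary properties.

\begin{itemize}
\item[(E1)] The spaces $H_s(Y,W)$ and $H_s(W,Y)$ are orthogonal complements under the trace pairing. Hence $\sum_s\tr\bigl(\Phi'_s(\Phi_{s+1}-\Phi_s)\bigr)$ is a perfect pairing between $\Ext(Y,W)$ and $\Ext(W,Y)$.
\item[(E2)] Triangle moves, and cancellations and pinches of monochromatic bigons, preserve $\Ext(W,Y)$ and commute with forming $Y*_bW$. Indeed, $H_s$ is constant along such a bigon. Along a triangle, it is spanned by matrix units for fixed bases, each of which enters or leaves at most once.
\item[(E3)] At a bump, $H_s$ is a hyperplane in $H_{s-1}=H_{s+1}$. Deleting the bump replaces $\Ext(W,Y)$ by a quotient, and it is a cancellation in $Y*_bW$.
\item[(E4)] At a tip, $H_{s-1}=H_{s+1}$ is a hyperplane in $H_s$. The class of the jump in the quotient is the \emph{value} of $b$ at the tip. Deleting the tip replaces $\Ext(W,Y)$ by the kernel of this linear function. In $Y*_bW$ the tip can be cancelled if the value is zero, and pinched otherwise.
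\item[(E5)] If $W'$ is in a position relative to $Y*_bW$, then the sequence
\[
\Ext(W',Y)\longrightarrow\Ext(W',Y*_bW)\longrightarrow\Ext(W',W)
\]
is exact. The first map kills $b\circ\eps$ for every $\eps\in\bigcap_sH_s(W',W)$.
\item[(E6)] Let $W$ be rigid and let $W'$ be a parallel copy running just above it. Cocycles for $\Ext(W',W)$ are deformations of $W$, so this space is zero. By (E1), $\Ext(W,W')=0$ as well. The latter remains true if we push $W$ up across $W'$ to make one tip. For all the other jumps are nilpotent, so taking the trace of the sum of the jumps shows that the value at this tip is zero.
\end{itemize}

\begin{lemma}\label{lem:attach}
Let $Y$ be a model and let $W$ be a rigid gallery, in a position such that $\Ext(W,Y)$ is spanned by one class $b$, possibly zero. Choose a variable $u$ among the $u_i$ that does not occur in $Y$ or $\Gamma$. Decorate each cell $c$ of $Y*_bW$ by the product of the two volume elements and $u^{\dim W_c}$. Then $Y*_bW$ is a model, with the same group $\Gamma$.
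\end{lemma}

\begin{proof}
The new weights are constant. The bases in \eqref{eq:area} can be chosen block triangular, with the $V$-block equal to $u$ times a complex matrix. This gives (M2).

Consider a deformation $(A_s)$ as in (M1). The weights along the strands of $W$ are fixed. So we may assume that $A_{s+1}-A_s$ has zero diagonal entries on these strands. Let $\pi_s$ be the projection onto the graph of $\Phi_s$ along $U$. It preserves both flags at the $s$th crossing, and so
\[
0=\sum_s\tr\bigl((A_{s+1}-A_s)\pi_s\bigr)=-\sum_s\tr\bigl(A_{s+1}(\Phi_{s+1}-\Phi_s)\bigr).
\]
Thus the class in $\Ext(Y,W)$ given by the components $U\to V$ of the $A_s$ pairs to zero with $b$. It vanishes by (E1), so we may assume that every $A_s$ preserves $U$.

The induced deformation of $Y$ comes from a derivation that kills $u$, modulo $\gl(U)$. The induced deformation of $W$ comes from $\gl(V)$. After subtracting these, we are left with a class in $\Ext(W,Y)$. This is a multiple of $b$, and so it is induced by a multiple of $u\,\partial/\partial u$, modulo $\gl$.
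\end{proof}

Note that the weight produced by pinching a tip is $u$ times the value of $b$, measured using the decorations.

\begin{theorem}\label{thm:ext}
In the situation of Lemma~\ref{lem:attach}, we have $\Lambda(Y*_bW)\sim\Lambda(Y)$.
\end{theorem}

\begin{proof}
We may freely apply the moves in (E2), delete bumps, and delete tips where $b$ has value zero. Each of these operations preserves the hypotheses and, by Proposition~\ref{prop:chart}, the equivalence classes of both charts. Let $r=\dim V$. We use induction on the \emph{complexity} of $W$, which is the sum of $r-j$ over the letters $\sigma_j$ of its word.

\emph{Step 1: complexity zero.} Here $W$ is a direct sum of galleries in one-dimensional spaces, and $b$ is supported on one of them. A split summand does not affect the chart, so we may assume that $W$ has a single strand.

Suppose that, along this strand, a crossing where $Y$ goes up is followed immediately by one where $Y$ goes down. Between them, the crossings below $W$ can be commuted away. Using moves, we reduce the word above $W$ to one in which the lowest possible letter occurs at most once. The other letters can then be commuted away too. What remains is either a bump, which we delete, or an empty triangle, where a move reverses the order of the two crossings.

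This process terminates with all the downward crossings before all the upward ones. Then $H_s$ first increases and then decreases, so $\Ext(W,Y)=0$. The extension splits and the two charts are equal.

\emph{Step 2: choosing a cell.} Now suppose that the word of $W$ is not empty. Its lowest letter occurs at least twice, because the gallery is closed. Take two consecutive occurrences of this letter $\sigma_j$. If $\sigma_{j+1}$ occurs at least twice between them, pass to two consecutive such occurrences, and repeat. We arrive at a cell $f$ of the diagram of $W$ which has a single lower edge, on a strand $\gamma$. It is either a bigon with upper edge $\alpha$, or a triangle with upper edges $\alpha$ and $\beta$, from left to right. If no strand of $Y$ meets $f$, then the move at $f$ lowers the complexity and we are done.

The strands of $Y$ enter and leave $f$. Let $N$ be the number of entries through $\alpha$ that have a later exit through $\alpha$, plus the number of exits through $\beta$ that have an earlier entry through $\beta$. With $W$ and $f$ fixed, we argue by induction on $N$, for all models $Y$ and all positions at once.

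\emph{Step 3: simplifying inside the cell.} Consider triangle moves on empty triangles properly inside $f$, and removals of bumps and of empty bigons of $Y$ inside $f$. None of these increases $N$. Indeed, on an upper edge they can only delete crossings, permute crossings of the same kind, or replace an entry followed by an exit with an exit followed by an entry. Use them to minimise the number of crossings in the closed cell $f$.

Recall Steinitz's lemma (see \cite[\S1]{HS}): a bigon or triangle that contains no other bigon can be emptied by moves on empty triangles inside it. By minimality, $f$ now contains no bigon between two arcs of $Y$, and no arc with both ends on $\gamma$. Also, the first crossing on $\alpha$, if there is one, is an entry. Otherwise its arc would cut off a triangle at the left corner, which we could empty and remove. Similarly, the last crossing on $\beta$ is an exit.

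If no arc has both ends on $\alpha$ or both ends on $\beta$, then the lemma shows that $f$ is empty. So suppose that some arc has both ends on $\alpha$; the other case is the mirror image. Applying the lemma once more, we obtain a tip $i$ on $\alpha$. Deleting $i$ lowers $N$, so we may assume that $b$ has non-zero value at $i$.

The strand of $Y$ making the first entry through $\alpha$ bounds the cell above the left corner of $f$. Just to the left of that corner, push $\gamma$ up across this strand to make a new tip $l$. There is then an empty triangle above the corner. The move at this triangle removes the first entry from $\alpha$, and so it lowers $N$.

Write $W_i$ for $W$ in the given position, $W_{il}$ for the position with $l$ added, and $W_l$ for the position with $l$ added and $i$ deleted. If $\Ext(W_{il},Y)$ is still spanned by $b$, then induction applies to $W_{il}$, and we finish by cancelling $l$. Otherwise, by (E4), it has a basis $b,b'$, where $b'$ spans $\Ext(W_l,Y)$ and has non-zero value at $l$.

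\emph{Step 4: two copies of $W$.} We form two galleries in $U\oplus V\oplus V$,
\[
Y_1=(Y*_bW_i)*_{b'}W_l,\qquad Y_2=(Y*_{b'}W_l)*_bW_{il}.
\]
In $Y_2$, the copy $W_{il}$ runs just above $W_l$ everywhere. In $Y_1$, the copy $W_i$ runs just above $W_l$, except near $l$, where $W_l$ rises across $W_i$ to make its tip and then returns. By (E5) and (E6), the space $\Ext(W_l,Y*_bW_i)$ is spanned by $b'$ and the space $\Ext(W_{il},Y*_{b'}W_l)$ is spanned by $b$. So all these galleries are models. We claim that induction on $N$ gives
\[
\Lambda(Y*_{b'}W_l)\sim\Lambda(Y),\qquad
\Lambda(Y_1)\sim\Lambda(Y*_bW_i),\qquad
\Lambda(Y_2)\sim\Lambda(Y*_{b'}W_l).
\]

The first holds because $i$ has been deleted. For the second, use triangle moves to slide the crossing where $W_l$ returns along $\gamma$, until it is past the right corner of $f$. Then no strand of $W_i$ meets the cell $f$ of $W_l$. So again $N$ has dropped, because $i$ has been deleted.

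For the third, make the triangle move above the left corner of the cell $f$ of $W_{il}$. If $f$ is a bigon, then $W_l$ does not meet its upper edge. If $f$ is a triangle, then $W_l$ adds one entry at the very end of $\alpha$ and one exit at the very beginning of $\beta$. These do not affect $N$. So $N$ has dropped here too, and the claim follows.

Finally, $Y_1$ and $Y_2$ agree except near $l$. There the three strands involved are, from the bottom, the lower copy of $W$, the upper copy of $W$, and a strand of $Y$. With this numbering, the local words are
\[
\sigma_1\sigma_2\sigma_2\sigma_1\ \text{ in }Y_1,\qquad \sigma_2\sigma_1\sigma_1\sigma_2\ \text{ in }Y_2.
\]
Both middle bigons can be pinched, since $b'$ has non-zero value at $l$. If we use the same variables $u$ for corresponding copies, then the two new weights agree up to sign. The pinched galleries differ by a triangle move, up to rescaling the middle volume element by $\Gamma$. Hence $\Lambda(Y_1)\sim\Lambda(Y_2)$, which completes the proof.
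\end{proof}

\section{Constructing a gallery from a rigid module}\label{sec:mod}

In this section $m$ and $n$ need not be coprime. Let $W_1,\dots,W_n$ be subspaces of an $r$-dimensional space $V$, whose codimensions add up to $mr$. They define an element $D$ of degree $r$ in the coordinate ring of $\Gr_{m,n}$, up to a scalar, by
\begin{equation}\label{eq:D}
D=\det\Bigl(\Hom(\CC^m,V)\longrightarrow\bigoplus_aV/W_a\colon\ \phi\mapsto\bigl(\phi(v_a)\bigr)_a\Bigr).
\end{equation}

\begin{theorem}\label{thm:gallery}
Let $M\in\CM(A)$ be rigid and indecomposable, of rank $r\geq2$. There is a rigid gallery $W$ in $V=\CC^r$, whose strands form a single closed curve and whose stabiliser consists of scalars. Its flags contain, in order, subspaces $W_1,\dots,W_n$ with $\dim W_a=\dim M_a/M_{a-1}$, and the following hold.
\begin{itemize}
\item[(i)] The basis element $\Psi_M$ occurs in $D$ with non-zero coefficient.
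\item[(ii)] Suppose that $W_1=0$ and $W_n=V$. Replace these by the line and the hyperplane of the base flag, respectively. Then the resulting determinant $D'$ is non-zero.
\end{itemize}
\end{theorem}

We first explain how to compute the leading term of such a determinant. Fix a sufficiently small rational number $\eta>0$, and let $\cO$ be a ring $\CC[[t^{1/e}]]$ containing the fractional powers of $t$ that we need. A bar denotes reduction modulo the maximal ideal.

A \emph{polygon} is a chain of $\cO$-lattices $L_0\subseteq\dots\subseteq L_p$ of rank $r$, such that $L_p$ is a scalar multiple of $L_0$ and $L_j/L_{j-1}\cong(\cO/t^{\lambda_j})^{d_j}$. Its $j$th \emph{edge} has length $\lambda_j>0$ and dimension $d_j$. A subspace $E$ of dimension $d_j$ \emph{directs} this edge if $E\cap L_j$ maps onto $L_j/L_{j-1}$. Equivalently,
\begin{equation}\label{eq:hecke}
L_j=L_{j-1}+t^{-\lambda_j}(E\cap L_{j-1}).
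\end{equation}
The operations \eqref{eq:hecke} for two nested subspaces commute.

Fix a word with $p$ marked places, in order and not necessarily distinct. A \emph{weak gallery} is one in which consecutive flags are allowed to coincide. It \emph{follows} the polygon if the flag at the $j$th place contains a subspace directing the $j$th edge, for all $j$.

These weak galleries are the $\cO$-points of a scheme $\cG$, built from right to left. Start with the flag scheme of $L_p$. At each letter, take the $\mathbb P^1$-bundle of choices for the previous flag. At the $j$th place, restrict to the open set where the flag directs the edge, and pass from the flag scheme of $L_j$ to that of $L_{j-1}$. On special fibres, this passage remembers only the flags induced on the image $C$ of $L_{j-1}$ in $\bar L_j$ and on $\bar L_j/C$. Finally, impose the condition that the first and last flags agree.

Call the polygon \emph{regular} if it begins with edges of dimensions $1,\dots,r-1$, all marked at the base flag.

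\begin{lemma}\label{lem:tower}
For a regular polygon, every point of the special fibre of $\cG$ lifts to an $\cO$-point. If there are any $\cO$-points, then they are dense in a single irreducible component of the variety of weak galleries with the given word.
\end{lemma}

\begin{proof}
Before the closing condition is imposed, we have an open subscheme of an iterated $\mathbb P^1$-bundle over the scheme of last flags. By regularity, the first flag is constant on the special fibre. Hence $\cG$ is smooth over $\cO$ along its special fibre, and this fibre is open in an iterated $\mathbb P^1$-bundle over a point. It is therefore irreducible or empty, and both claims follow.
\end{proof}

A polygon is \emph{near} a module $M$ if it has $n$ \emph{long} edges, of lengths $1+O(\eta)$ and dimensions $\dim M_a/M_{a-1}$, such that the $a$th joins lattices within $O(\eta)$ of $M_{a-1}$ and $M_a$. Its other edges are required to be \emph{short}, of length $O(\eta)$. The number of edges and all implied constants will be bounded independently of $\eta$. For a weak gallery following such a polygon, the subspaces directing the long edges define a determinant \eqref{eq:D}.

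\begin{proposition}\label{prop:leading}
Consider a regular polygon near $M\in\CM(A)$, with $\cG(\cO)$ non-empty. Suppose that the determinants of all points of $\cG(\cO)$ lie on one line. Then the generic such determinant is non-zero. If $M$ is rigid, then $\Psi_M$ occurs in it.
\end{proposition}

\begin{proof}
We describe an operation on two consecutive edges, other than the first $r-1$. Let $L$ be their common vertex and let $\lambda$ be the smaller of their lengths. Let $L^-\subseteq L\subseteq L^+$ be the lattices at distance $\lambda$ from $L$ along the two edges. Write
\[
L/(L^-+t^\lambda L^+)\cong\bigoplus_{k=1}^q\cO/t^{\mu_k},\qquad 0<\mu_k\leq\lambda,
\]
and let $\mu$ be the minimum of $\lambda$ and the $\mu_k$.

Take a point of the special fibre of $\cG$. Let $F\ni\bar E$ and $F'\ni\bar E'$ be its flags in $\bar L$ at the two places, with the subspaces of the two given dimensions. The image $C$ of $L^-$ in $\bar L$ is complementary to $\bar E$. Choose a complement $C'$ to $C$ such that $F'$ is compatible with $C\oplus C'$. Act on the flags between the two places by scaling $C$, and let the scalar tend to zero. This fixes $F'$ and the flags that $F$ induces on $C$ and $\bar L/C$. So the limit is again a point of the special fibre. For this point $\bar E=C'$, and hence $\bar E\cap\bar E'$ has codimension $q$ in $\bar E$.

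Replace the part between the two places by a shortest sequence of adjacent flags from $F$ to $F'$, passing through a flag that contains
\[
\bar E\cap\bar E'\subseteq\bar E'\subseteq\bar E+\bar E'.
\]
Any two flags joined by a weak sequence with the new word are also joined by one with the old word. So the new scheme $\cG$ still satisfies the hypothesis, and it has an $\cO$-point lifting our point by Lemma~\ref{lem:tower}. For this lift, and so for the generic one, the directing subspaces $E,E'$ satisfy $\dim E/(E\cap E')=q$.

By the choice of $\mu$, the modules $E'\cap L$ and $E\cap E'\cap L$ have the same image in $L/(L^-+t^\mu L)$. Hence $L$ has a basis adapted to $E$, $E'$ and $L^-+t^\mu L$. This basis shows that we may shorten both edges by $\mu$, if we insert after them two edges of length $\mu$, directed by $E\cap E'$ and $E+E'$. We mark the second edge and the two new ones at the flag chosen above. Our lift follows both polygons. By Lemma~\ref{lem:tower}, they determine the same irreducible family of galleries.

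The operation subtracts $\mu$ from $\lambda$ and from each $\mu_k$. So one of the two original edges disappears after at most $r+1$ repetitions.

We now use induction on the codimension of the submodule of $M$ generated by $M_0$. If $\eps_a(M)=0$ for all $1\leq a<n$, then $M$ is generated by $M_0$. In this case the determinant is $\Delta_{1\cdots m}^r=\Psi_M$.

Otherwise choose $a$ with $\eps=\eps_a(M)>0$. Use the operation to eliminate the short edges between the long edges $a$ and $a+1$, starting from the right. This does not change the subspaces directing the long edges. Then apply it repeatedly to these two long edges. Exactly $\eps$ of the $\mu_k$ are $1+O(\eta)$, and the others are $O(\eta)$. So there is a round with $q=\eps$ and $\mu=1+O(\eta)$, after which we stop. The polygon is now near $E_aM$, and its two new long edges are directed by $W_a\cap W_{a+1}$ and $W_a+W_{a+1}$.

For a generic gallery of this last round, substitute $v_{a+1}+cv_a$ for $v_{a+1}$ in \eqref{eq:D}. Row operations remove $c$ from the rows belonging to $W_a^\perp\cap W_{a+1}^\perp$, which leaves $\eps$ rows involving $c$. So the degree in $c$ is at most $\eps$, and the coefficient of $c^\eps$ is the determinant for the new polygon, up to a non-zero scalar. The new determinants therefore lie on one line, and induction applies to them. It follows that $D\neq0$ and $\eps_a(D)=\eps$. When $M$ is rigid, $\Psi_{E_aM}$ occurs in $E_aD$, and (B2) shows that $\Psi_M$ occurs in $D$.
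\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gallery}]
\emph{Step 1: the band.} The quotient $\bar M=M/tM$ is a module for a string algebra, in which $\ker x=\operatorname{im}y$ and $\ker y=\operatorname{im}x$. So it is a sum of band modules \cite{BR}. By rigidity, $\End(\bar M)=\End(M)/t\End(M)$, which is local of dimension $r^2$. Thus $\bar M$ is a single band module. It is given by a primitive cyclic word of length $r_0n$ and a Jordan block of size $j$, where $r=jr_0$.

Index the letters by $p\in\ZZ/r_0n$. For $j=1$, the module has a basis $(e_p)$, with $e_p$ at the vertex $p$ modulo $n$. Up to scalars, either $xe_{p-1}=e_p$ or $ye_p=e_{p-1}$, and we say that $p$ has \emph{type} $x$ or $y$ accordingly. Order the indices $p$ at each vertex lexicographically by the types of $p+1,p+2,\dots$, with $y<x$. This is a total order, because the word is primitive.

Let $\ell$ be the number of pairs $q<p$ at a common vertex such that $p$ has type $y$ and $q$ has type $x$. By \cite{Kr}, each such pair contributes $j^2$ endomorphisms, and $\dim\End(\bar M)=j+j^2\ell$. Hence $1=j(r_0^2-\ell)$, so that
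\[
j=1,\qquad \ell=r^2-1.
\]

\emph{Step 2: the gallery.} Under $p-1\mapsto p$, the order at the vertex $a-1$ becomes the order at $a$ with the indices of type $y$ moved to the front. Join these two orders by a shortest sequence of coordinate flags in $\bar M_a$. Doing this for all $a$ gives a word of length $\ell$, whose strands form a single closed curve. It also gives a point of the special fibre of the scheme $\cG$ for the polygon \eqref{eq:chain}.

This polygon is not regular, so we lift the point directly. Lift the $e_p$ to bases of the lattices. A lift of the last flag in $\bar M_a$ is given by a lower unitriangular matrix, and we apply this matrix to all the coordinate flags in $M_a$. Working from right to left, we obtain a map from lifts of the base flag to lifts of the base flag. In the passage from $a$ to $a-1$, the differential modulo $t$ sends the matrix unit for $(p,q)$ to a multiple of the one for $(p-1,q-1)$. This multiple is zero if $p$ and $q$ have different types. By primitivity, the differential of the whole map is nilpotent modulo $t$. Hensel's lemma gives a fixed point, that is, a gallery $W$ following \eqref{eq:chain}. Let $W_a$ be the subspace directing the $a$th edge.

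Choose a basis of $M_{a-1}$ that lifts the $e_{p-1}$ and is adapted to the flag at the $a$th place. Dividing its vectors in $W_a$ by $t$ gives a basis of $M_a$ that lifts the $e_p$. Moreover, if \emph{heights} $h_p$ differ by at most $1$, then the lattice spanned by the $t^{-h_p}e_p$ does not depend on the lifts. So $W_a$ still directs an edge of length $1$ when we rescale both lattices by such heights, kept constant along the strands.

Now insert $r-1$ edges of length $\eta$ at the start, directed by the subspaces of the base flag. They raise the height of the $k$th strand by $(r-k)\eta$. The polygon closes up provided that
\[
h_{p+n}=h_p+(r-k)\eta-\tfrac12(r-1)\eta
\]
whenever $p$ is the $k$th index at the vertex $0$. These equations have a solution of size $O(\eta)$, since $p\mapsto p+n$ is a single cycle and the increments add up to zero. Thus $W$ follows a regular polygon near $M$.

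\emph{Step 3: rigidity.} An endomorphism of $V$ preserving all the flags of $W$ has constant diagonal entries along the strands. So it is a scalar plus an element $\nu\in\bigcap_s\mathfrak n_s$. If $\nu$ preserves $L_0$, then $t^{-\eta}\nu$ preserves $L_{r-1}$. By \eqref{eq:hecke} it preserves all the later lattices, and so it preserves $L_0$. Hence $\nu=0$.

The variety of galleries is cut out in a product of $\ell$ flag varieties by $\ell$ conditions, each of codimension one less than the dimension of the flag variety. The cokernel of their differential is dual to $\bigcap_s\mathfrak n_s=0$. So the tangent space at $W$ has dimension $\ell=r^2-1$, which is the dimension of the orbit. Thus the orbit is open, and after a field extension $W$ is conjugate to a complex gallery. This gallery is rigid for any decoration, because on a single closed curve the weights determine the decoration up to a scalar automorphism.

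By Lemma~\ref{lem:tower}, all weak galleries following our regular polygon lie in the closure of this orbit. So their determinants lie on one line, and (i) follows from Proposition~\ref{prop:leading}.

\emph{Step 4: the second determinant.} In case (ii), all indices at the vertex $1$ have type $x$ and all those at the vertex $n$ have type $y$. So the first and last long edges are both marked at the base flag. Put $\lambda=1-2r^2\eta$. Replace the first long edge by one of length $\lambda$, directed by the line. Replace the last by one of length $\lambda$, directed by the hyperplane, and one of length $1-\lambda$, directed by $V$. This raises the heights by $\lambda$ along one arc of the closed curve, from the lowest strand at the first edge to the highest strand at the last. The heights still differ by at most $1$. So $W$ follows a second regular polygon, which is near the module obtained by putting $\eta=0$. Proposition~\ref{prop:leading} now gives $D'\neq0$.
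\end{proof}

\section{Reachability}\label{sec:reach}

Let $M$ be rigid and indecomposable of rank $r\geq2$. We begin by assuming that
\begin{equation}\label{eq:assume}
\gcd(m,n)=1,\qquad M_0=M_1,\qquad M_{n-1}=tM_n.
\end{equation}
Let $W$, $D$ and $D'$ be given by Theorem~\ref{thm:gallery}. Put $h=D/D'$ and let $X^\circ\subseteq X$ be the open set where $DD'\neq0$.

\begin{proposition}\label{prop:h}
The function $h$ and the open set $X^\circ$ satisfy the hypotheses of Theorem~\ref{thm:flow}.
\end{proposition}

\begin{proof}
Replace $W_n$ by the hyperplane of the base flag, keeping $W_1=0$. Place $P$ above $W$. For each $a$, push the lowest strand of $P$, where it carries $v_a$, down to the cell $W_a$ and back. In this position
\[
\Ext(W,P)=\Bigl\{(\zeta_a)\in\bigoplus_aW_a^\perp\ \Big|\ \sum_av_a\otimes\zeta_a=0\Bigr\},
\]
where $v_a\otimes\zeta_a$ is the total jump at the $a$th place. Since $D\neq0$, this space is spanned by one class $b$. Let $\beta_1$ and $\beta_n$ be its values at the tips for $a=1$ and $a=n$. By Cramer's rule, $\beta_n/\beta_1$ is a non-zero constant multiple of $h$.

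Let $Y=P*_bW$. Pinching both tips produces the weights $u\beta_1$ and $u\beta_n$. So $h$ lies in the chart of the pinched model. This chart is tame, by Proposition~\ref{prop:chart} and Theorem~\ref{thm:ext}.

To construct the action, let $P$ now be the gallery in $U=\CC^m$ of a point of $X^\circ$, and form $Y$ as above. Let $\cH$ be the space of maps $\psi=(\phi,\eps)\colon U\oplus V\to V$ that send $Y_c$ into $W_c$ for every cell $c$ other than the two tips. The first condition this imposes is that $\phi(v_a)\in W_a$ for $1<a<n$ and that $\phi(v_1)$ lies on the line of the base flag. As $D\neq0$, such maps $\phi$ form a one-dimensional space, and $\phi(v_1)\neq0$ unless $\phi=0$. The second condition is that $\phi\Phi_s+\eps$ preserves the flags of $W$ at the $s$th crossing. Now $(\phi\Phi_s)$ is a deformation of $W$, since its jumps $\phi(v_a)\otimes\zeta_a$ preserve the flags. By rigidity, $\eps$ exists and is unique up to adding a scalar. So $\dim\cH=2$.

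The two tips cut the closed curve of $W$ into two arcs. The diagonal entry of $\phi\Phi_s+\eps$ is constant along each arc, and it changes by $\zeta_1(\phi v_1)$ at the first tip. These two constants identify $\cH$ with $\CC^2$. For $z\in\CC^\times$, let $\psi_z$ be the element with constants $(1,z)$. Thus $\psi_1$ is the projection onto $V$.

The map $\psi_z$ sends $Y_c$ onto $W_c$ for every cell other than the two tips. So intersecting these $Y_c$ with $\ker\psi_z$ gives a gallery $P_z$ with the same word as $P$. This is a point of $X$, which depends algebraically on $z$ and $P$. There is a unique way to change the subspaces in the two tips so that $Y$ becomes an extension of $W$ by $P_z$. The cells on either side of each tip are unchanged, so the values at the tips remain non-zero. The space $\cH$ is also unchanged. Hence the maps $\phi$ for $P_z$ are the restrictions of elements of $\cH$, and a non-zero one does not vanish on $v_1$. Therefore $D(P_z)\neq0$, and then $D'(P_z)\neq0$ by Cramer's rule. We also have $(P_z)_{z'}=P_{zz'}$. So $\CC^\times$ acts on $X^\circ$.

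Let $(\phi,\eps)\in\cH$ have constants $(0,1)$. The derivative of $P_z$ at $z=1$ moves the flags by $A_s=-\Phi_s\phi$. Let $\delta$ be any tangent vector. By \eqref{eq:omega} and summation by parts,
\[
\omega(A,\delta)=2\sum_a\zeta_a(\phi\,\delta v_a).
\]
Differentiate the relation $\sum v_a\otimes\zeta_a=0$ and pair it with $\phi$. Since $\zeta_1(\phi v_1)=-\zeta_n(\phi v_n)=\pm1$, we obtain
\[
\sum_a\zeta_a(\phi\,\delta v_a)=-(\delta\zeta_1)(\phi v_1)-(\delta\zeta_n)(\phi v_n)=\pm\,\delta\log(\beta_n/\beta_1).
\]
As $\omega$ is a non-zero multiple of $\Omega$, this is the required identity.
\end{proof}

\begin{proposition}\label{prop:reach}
Under the assumptions \eqref{eq:assume}, the module $M$ is reachable and $D$ is a scalar multiple of $\Psi_M$.
\end{proposition}

\begin{proof}
No frozen variable divides $D$. Otherwise every basis element occurring in $D$ would have a projective summand in its generic module, by (B1), whereas $\Psi_M$ occurs in $D$. Also, $D$ has larger degree in $v_1$ than $D'$. Hence $h$ vanishes along some divisor of $X$.

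By Proposition~\ref{prop:h} and Theorem~\ref{thm:flow}, $h$ is a scalar multiple of a Laurent monomial in the cluster $(x_j)$ of a reachable object $T$. Some $x_k$ has positive exponent, and so $f=D/x_k$ lies in $\CC[X]$. Since $D$ is a unit on $X^\circ$, it is homogeneous for the action of $\CC^\times$. Thus $f$ is $\theta_h$-homogeneous. On the other hand, $1+\hat y_k$ is not, because $-\theta_h(\hat y_k)$ is the exponent of $x_k$ in $h$. By \eqref{eq:upper}, $f$ contains no negative powers of $x_k$.

The $\hat y_j$ form a basis of the lattice of monomials, so we can grade Laurent polynomials by the exponent of $\hat y_k$. Each homogeneous component $f_0$ of $f$ contains no negative powers of $x_k$, and it inherits \eqref{eq:upper} for the other indices. So $f_0\in\CC[X]$.

Expand $f_0$ in the basis (B3). Among the lowest terms of the basis elements that occur, the minimal ones survive in $f_0$, because lowest terms are distinct. Hence all these lowest terms have degree at least $\deg f_0$. In the same way, all the highest terms have degree at most $\deg f_0$. Therefore $\Ext^1_A(T_k,N)=0$ for every $\Psi_N$ occurring in $f_0$.

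By (B1), the restriction of $D=x_kf$ to $X$ is a combination of basis elements $\Psi_{T_k\oplus N}$. One of them is $\Psi_M$, since distinct basis elements of the same multidegree have distinct restrictions to $X$. As $M$ is rigid and indecomposable, $M\cong T_k$. Finally, $\Psi_M$ divides $D$ and both have degree $r$.
\end{proof}

\begin{theorem}\label{thm:main}
Every cluster tilting object in $\CM(A)$ is reachable. Hence $M\mapsto\Psi_M$ is a bijection from the isomorphism classes of rigid modules in $\CM(A)$ to the cluster monomials of $\CC[\Gr_{m,n}]$.
\end{theorem}

\begin{proof}
Let $M$ be rigid and indecomposable of rank at least two, with determinant $D$. Extend the chain \eqref{eq:chain} by an edge in front, labelled $0$, on which $x$ is invertible. Extend it also by one or more edges at the end, on which $y$ is invertible. This does not change endomorphisms or self-extensions. We obtain a rigid indecomposable module $M^+$ for $\Gr_{m+1,n'}$, and we can choose $n'$ coprime to $m+1$.

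The new edges add no crossings, so the gallery of $M$ also serves for $M^+$. The determinant $D^+$ of $M^+$ is the image of $D$ under the embedding $\Delta_I\mapsto\Delta_{I\cup\{0\}}$. By Proposition~\ref{prop:reach}, $D^+$ is a cluster variable, up to a scalar.

The embedding sends the initial cluster of $\CC[\Gr_{m,n}]$ into the initial cluster of $\CC[\Gr_{m+1,n'}]$, and it preserves the exchange relations. The denominator of $D^+$ involves only the images of the mutable variables. By (C2) and (C1), $D^+$ is obtained by mutating only at these. So $D$ is a multiple of a cluster variable $\Psi_N$, with $N$ reachable. Since $\Psi_M$ occurs in $D$, we have $M\cong N$.

Thus every indecomposable rigid module is reachable. Take two indecomposable summands of a cluster tilting object, and expand the character of one in a cluster containing the other. As there are no extensions between them, the $F$-polynomial does not involve the corresponding variable. So they are compatible, by (C2). By (C1), all the summands belong to one reachable cluster tilting object. The last assertion now follows from \cite{JKS16}.
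\end{proof}

\begin{theorem}\label{thm:preproj}
Any two basic maximal rigid modules for a preprojective algebra $\Pi$ of Dynkin type $A$ are related by a sequence of mutations.
\end{theorem}

\begin{proof}
Maximal rigid $\Pi$-modules are cluster tilting \cite{GLS06}. By \cite{BIRS}, the stable endomorphism algebra $J'$ of the one attached to the reduced word $(s_1)(s_2s_1)(s_3s_2s_1)\cdots$ is a Jacobian algebra. Its quiver is a triangle in the triangular lattice, and its potential is the signed sum of the small triangles. The stable endomorphism algebra $J$ of the initial object of $\CM(A)$ has the same description, with a parallelogram in place of the triangle \cite{BIRS,JKS16}. For large $m$ and $n-m$, the parallelogram contains the triangle. Then $J'\cong J/JeJ$ for an idempotent $e$.

By \cite{AIR}, the cluster tilting objects of the two stable categories correspond to the support $\tau$-tilting modules for $J'$ and $J$, compatibly with mutation. Those for $J'$ are those for $J$ that are annihilated by $e$. They correspond to the cluster tilting objects of $\CM(A)$ containing a certain fixed rigid summand. By Theorem~\ref{thm:main} and (C1), these are connected by mutations that fix this summand.
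\end{proof}

\begin{thebibliography}{99}
\bibitem{AIR} T.~Adachi, O.~Iyama, I.~Reiten, \emph{$\tau$-tilting theory}, Compos. Math. 150 (2014).
\bibitem{BKL} M.~Barot, D.~Kussin, H.~Lenzing, \emph{The cluster category of a canonical algebra}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{BFZ} A.~Berenstein, S.~Fomin, A.~Zelevinsky, \emph{Cluster algebras III: upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).
\bibitem{BIRS} A.~B.~Buan, O.~Iyama, I.~Reiten, D.~Smith, \emph{Mutation of cluster-tilting objects and potentials}, Amer. J. Math. 133 (2011).
\bibitem{BMRRT} A.~B.~Buan, B.~R.~Marsh, M.~Reineke, I.~Reiten, G.~Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. 204 (2006).
\bibitem{BR} M.~C.~R.~Butler, C.~M.~Ringel, \emph{Auslander-Reiten sequences with few middle terms and applications to string algebras}, Comm. Algebra 15 (1987).
\bibitem{CL} P.~Cao, F.~Li, \emph{The enough $g$-pairs property and denominator vectors of cluster algebras}, Math. Ann. 377 (2020); arXiv:1803.05281.
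\bibitem{CGGS} R.~Casals, E.~Gorsky, M.~Gorsky, J.~Simental, \emph{Algebraic weaves and braid varieties}, arXiv:2012.06931.
\bibitem{De} V.~Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).
\bibitem{DWZ} H.~Derksen, J.~Weyman, A.~Zelevinsky, \emph{Quivers with potentials and their representations II}, J. Amer. Math. Soc. 23 (2010).
\bibitem{Fei} J.~Fei, \emph{Combinatorics of $F$-polynomials}, Int. Math. Res. Not. (2023); arXiv:1909.10151.
\bibitem{FZ} S.~Fomin, A.~Zelevinsky, \emph{Cluster algebras IV: coefficients}, Compos. Math. 143 (2007).
\bibitem{FG} C.~Fu, Y.~Gyoda, \emph{Compatibility degree of cluster complexes}, Ann. Inst. Fourier 74 (2024); arXiv:1911.07193.
\bibitem{GLS06} C.~Geiss, B.~Leclerc, J.~Schr\"oer, \emph{Rigid modules over preprojective algebras}, Invent. Math. 165 (2006).
\bibitem{GLS08} C.~Geiss, B.~Leclerc, J.~Schr\"oer, \emph{Partial flag varieties and preprojective algebras}, Ann. Inst. Fourier 58 (2008).
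\bibitem{GLS11} C.~Geiss, B.~Leclerc, J.~Schr\"oer, \emph{Kac-Moody groups and cluster algebras}, Adv. Math. 228 (2011).
\bibitem{GLS12} C.~Geiss, B.~Leclerc, J.~Schr\"oer, \emph{Generic bases for cluster algebras and the Chamber Ansatz}, J. Amer. Math. Soc. 25 (2012).
\bibitem{GHK} M.~Gross, P.~Hacking, S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).
\bibitem{HK} P.~Hacking, A.~Keating, \emph{Homological mirror symmetry for log Calabi-Yau surfaces}, Geom. Topol. 26 (2022).
\bibitem{HS} J.~Hass, P.~Scott, \emph{Shortening curves on surfaces}, Topology 33 (1994).
\bibitem{JKS16} B.~T.~Jensen, A.~King, X.~Su, \emph{A categorification of Grassmannian cluster algebras}, Proc. Lond. Math. Soc. 113 (2016).
\bibitem{JKS22} B.~T.~Jensen, A.~King, X.~Su, \emph{Categorification and the quantum Grassmannian}, Adv. Math. 406 (2022); arXiv:1904.07849.
\bibitem{KLM} M.~Kapovich, B.~Leeb, J.~Millson, \emph{Polygons in buildings and their refined side lengths}, Geom. Funct. Anal. 19 (2009).
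\bibitem{Kr} H.~Krause, \emph{Maps between tree and band modules}, J. Algebra 137 (1991).
\bibitem{Lu} G.~Lusztig, \emph{Semicanonical bases arising from enveloping algebras}, Adv. Math. 151 (2000).
\bibitem{Me} A.~Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.
\bibitem{MS} G.~Muller, D.~Speyer, \emph{Cluster algebras of Grassmannians are locally acyclic}, Proc. Amer. Math. Soc. 144 (2016).
\bibitem{Pl} P.-G.~Plamondon, \emph{Generic bases for cluster algebras from the cluster category}, Int. Math. Res. Not. (2013).
\bibitem{Sch} A.~Schofield, \emph{Semi-invariants of quivers}, J. London Math. Soc. 43 (1991).
\bibitem{Sc} J.~Scott, \emph{Grassmannians and cluster algebras}, Proc. London Math. Soc. 92 (2006).
\bibitem{STZ} V.~Shende, D.~Treumann, E.~Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).
\end{thebibliography}

\end{document}
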